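# No incongruent ground states in the two-dimensional Edwards–Anderson spin glass

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, almost surely, any two ground states of the Edwards–Anderson model on $\mathbb Z^2$ agree outside a set of bonds of density zero. This covers all ground states, including those produced by coupling-dependent boundary conditions. More strongly, every configuration with subextensive excess energy is close to one canonical ground state. The couplings may have any symmetric atomless law of finite variance. The theorem also holds for the three-dimensional random-plaquette gauge model. The proof compares the system with copies in which the interactions along a path have been flipped.

## 1. Results

Let $d\ge2$. Put i.i.d. couplings $J_e$ on the edges of $\mathbb Z^d$, with a symmetric atomless law $\nu$ of variance 1. A *configuration* assigns signs $s_e=\pm1$ to the edges so that $\prod_{e\ni x}s_e=1$ at every vertex $x$. Its formal energy is $-\sum_e J_es_e$. It is a *ground state* if $\sum_{e\in C}J_es_e\ge0$ for every finite edge set $C$ with all degrees even.

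For $d=2$ this is the Edwards–Anderson (EA) model in bond variables. The spins sit on the faces, $s_e$ is the product of the two spins adjacent to $e$, and a configuration is a spin configuration up to global reversal. For $d=3$ it is the random-plaquette Ising gauge model on the dual lattice, modulo gauge transformations.

Following Huse and Fisher [HF], two ground states are *incongruent* if they differ on a set of edges of positive upper density.

Write $\Lambda_n=\{1,\dots,n\}^d$ and $B_R=[-R,R]^d\cap\mathbb Z^d$. For a cube $\Lambda$, let $E(\Lambda)$ be the set of edges with at least one endpoint in $\Lambda$. A configuration on $\Lambda$ is a sign assignment on $E(\Lambda)$ satisfying the constraints at the vertices of $\Lambda$. Its energy is $H_\Lambda(s)=-\sum_{e\in E(\Lambda)}J_es_e$. For $d=2$ this is the EA model with free boundary conditions.

**Theorem 1.** There is a ground state $s^*=s^*(J)$, measurable and translation-equivariant in $J$, with the following properties.

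**(a) No incongruence.** Almost surely, every ground state $s$ satisfies
$$\#\{e\in E(B_R):s_e\ne s_e^*\}=o(R^d).$$

**(b) Stability.** Let $Y_{n,\delta}$ be the maximum of $\#\{e\in E(\Lambda_n):s_e\ne s^*_e\}$ over all configurations with $H_{\Lambda_n}(s)\le\min H_{\Lambda_n}+\delta n^d$. Then
$$\lim_{\delta\downarrow0}\limsup_{n\to\infty}n^{-d}\,\mathbb E Y_{n,\delta}=0 .$$

**(c) Uniqueness.** Under every translation-invariant joint law of $J$ and a ground state $s$, we have $s=s^*(J)$ almost surely.

**Corollary 2.**

(i) For $d=2$, the bond variables of the periodic and antiperiodic EA ground states converge locally in probability to $s^*$.

(ii) For Gaussian $\nu$, the variable $n^{-d/2}(\min H_{\Lambda_n}-\mathbb E\min H_{\Lambda_n})$ converges in law to a nondegenerate Gaussian.

### Previous results and what is new

Newman and Stein [NS1] proved that two ground states sampled from the periodic metastate of the planar EA model either coincide or differ by a single domain wall of positive density. Arguin, Damron, Newman and Stein [ADNS] proved uniqueness for a metastate on the half-plane. Arguin and Damron [AD] showed that the half-plane has one or infinitely many ground state pairs.

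The strongest previous statement for the full plane is in a recent paper of Newman and Stein [NS2], continued in [NS3]. It says that the translation-covariant metastate is unique and supported on one ground state pair. That work considers only ground states generated by coupling-independent boundary conditions. For the coupling laws treated there, Corollary 2(i) is their statement, and we do not claim it as new.

Theorem 1 goes further in three ways:

- It covers all ground states simultaneously, and all invariant joint laws, with no metastate or coupling-covariance assumption.
- It covers all configurations with $o(n^d)$ excess energy.
- It allows bounded couplings, assumes only two moments, and holds for the model above in every dimension $d\geq 2$.

We use no result from [NS1–NS3]. We do not exclude exceptional ground states that differ from $s^*$ on a nonempty set of density zero.

### The idea

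Contucci, Giardinà and Giberti [CGG] exploit two facts about flipping the couplings in a set. The flip preserves the law of the disorder. The resulting free energy difference has variance bounded by a constant times the size of the flipped set. We apply both facts to paths.

Suppose a domain wall of positive density exists. A theorem of Sebő on minimum joins lets us show that a suitable flip leaves the wall almost unchanged and reverses the signs of the energies along half of it. The energy along $n$ steps of the wall must then grow like $n^{1/2-o(1)}$ or faster. The variance bound shows that it is at most $n^{1/3}$, which is a contradiction. A perturbation argument then extends the conclusion to all ground states.

## 2. Joins and flips

Write $\oplus$ for symmetric difference, and $\operatorname{odd}(F)$ for the set of odd-degree vertices of an edge set $F$. If $\operatorname{odd}(F)=S$, then $F$ is an *$S$-join*. Put
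$$\ell_e=|J_e|,\qquad T=\Big\{x:\prod_{e\ni x}J_e<0\Big\}.$$
The indicators of $T$ are independent fair bits, independent of $\ell$. Almost surely, distinct finite edge sets have distinct lengths $\ell(F)=\sum_{e\in F}\ell_e$. We call this *genericity*.

The map $s\mapsto M=\{e:J_es_e<0\}$ identifies configurations with $T$-joins, and the energy is $2\ell(M)$ plus a constant. This reformulation is classical [BMRU], and Loebl [Lo] used it to study incongruence. Define $w_M(e)=-\ell_e$ for $e\in M$ and $w_M(e)=\ell_e$ otherwise. Ground states correspond to *minimal* joins, those with $w_M(C)\ge0$ for all finite even $C$.

Let $Z_\Lambda$ be the total length of the edges touching the surface vertices of a cube $\Lambda$. If $M$ is minimal and $F\subset E(\Lambda)$ has the same degree parities as $M$ in $\Lambda$, then
$$\ell(M\cap E(\Lambda))\le \ell(F)+Z_\Lambda. \tag{1}$$
Indeed, the part of $M\oplus F$ with both endpoints in $\Lambda$ has odd vertices only on the surface. The surface is connected, so this part can be made even by changing surface edges. Minimality then gives (1).

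"Stationary" means jointly invariant under translations. We use the mass-transport principle, $\mathbb E\sum_y f(0,y)=\mathbb E\sum_y f(y,0)$ for equivariant $f\geq0$, and two standard consequences. A stationary random set is empty or infinite. Moving the origin by an equivariant bijection of $\mathbb Z^d$ preserves a stationary law.

### Bulk limits

A *finite system* is a cube $\Lambda$ together with a deterministic real function $\Phi$ of the signs on the edges leaving $\Lambda$. Let $\mathcal E(J)=\min(H_\Lambda+\Phi)$. The minimizer $s^{\Lambda,\Phi}$ is almost surely unique.

Take finite systems with sides tending to infinity. Translate each so that an independent uniform vertex of its cube is at the origin. A *bulk limit* is a subsequential weak limit of the laws of $(\ell,T,M)$, where $M$ is the join of the minimizer. This is a version of the Aizenman–Wehr construction [AW]. A bulk limit is stationary, and its join is minimal.

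Sections 2–6 prove the following.

**Proposition 3.** There is an equivariant measurable function $M^*$ such that $M=M^*(\ell,T)$ almost surely in every bulk limit.

For $\Phi=0$ we record more data. For finite $X\subset\mathbb Z^d$, let $M_X$ be the shortest $F\subset E(\Lambda)$ with $\operatorname{odd}(F)\cap\Lambda=(T\oplus X)\cap\Lambda$. Let
$$\lambda_X(x)=\ell(M_{X\oplus\{x\}}),$$
regarded as a function of $x$ modulo additive constants. For neighbours $x,y$ we have $|\lambda_X(x)-\lambda_X(y)|\le\ell_{xy}$, so these data are tight. Fix a stationary subsequential limit
$$\omega=\big(\ell,T,(M_X)_X,(\lambda_X)_X\big).$$
Abbreviate $M=M_\emptyset$, $M_x=M_{\{x\}}$ and $\lambda=\lambda_\emptyset$. Each $M_X$ is a minimal $(T\oplus X)$-join.

The *flip at $z$* is the map
$$\tau_z:\quad T\mapsto T\oplus\{z\},\qquad M_X\mapsto M_{X\oplus\{z\}},\qquad\lambda_X\mapsto\lambda_{X\oplus\{z\}}.$$
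In finite volume it is induced by reversing the couplings along a path from $z$ out of the cube. Hence $\tau_z$ preserves the law of $\omega$.

Let $M'$ come from any bulk limit, sampled independently of $\omega$ given $(\ell,T)$. Put $w=w_M$ and $w'=w_{M'}$.

**Lemma 4.**

(i) $\mathbb E(\lambda(x)-\lambda(y))^2\le|x-y|_1$.

(ii) Call a pair $\{x,y\}$ *negative* if there are finite $\{x,y\}$-joins $P,P'$ with $w(P)+w'(P')<0$. For distinct $z_1,\dots,z_k$, the probability that all pairs among them are negative is at most $1/k$.

(iii) For every edge $e$ and measurable function $\Psi$,
$$\mathbb P\big(\ell_e=\Psi(M,M',(\ell_f)_{f\ne e})\big)=0.$$

*Proof.* Let $J^A$ denote $J$ with the signs on $A$ reversed.

(i) Let $A$ be a shortest lattice path from $x$ to $y$. In finite volume, applying $\tau_y$ shows that $\lambda(x)-\lambda(y)$ has the law of $\frac12(\mathcal E(J^A)-\mathcal E(J))$. Given the couplings outside $A$, this is an odd function of $J|_A$, and it is 1-Lipschitz in each coordinate. The Efron–Stein inequality bounds its second moment by $|A|$. The bound passes to the limit. This is the zero-temperature form of the variance bound in [CGG, Lemma 2].

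For (ii) and (iii), we first note that $(\ell,M,M')$ is a weak limit of pairs of finite systems with the same couplings and independent translations. The marginal of $(\ell,T)$ is fixed, so weak convergence persists when a test function is multiplied by a bounded measurable function of $(\ell,T)$. Sending the second cube to infinity and then the first therefore gives the conditionally independent coupling. Now take a diagonal sequence.

(ii) First restrict $P,P'$ to a fixed box containing the $z_i$, and let both cubes contain this box. Let $\mathcal G$ be the sum of the two minimal energies. Fix paths $A_i$ from $z_1$ to $z_i$ in the box, with $A_1=\emptyset$.

If $\operatorname{odd}(P)=\operatorname{odd}(A)$, reversing the minimizer on $P\oplus A$ shows that $\mathcal E(J^A)\le\mathcal E(J)+2w(P)$. So the event in question implies
$$J\in\mathcal C:=\{J:\mathcal G(J^{A_i\oplus A_j})<\mathcal G(J)\text{ for all }i\ne j\}.$$
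The $k$ events $\{J^{A_i}\in\mathcal C\}$ are disjoint and equally likely, so $\mathbb P(\mathcal C)\le1/k$. The restricted event is open in $(\ell,M,M')$, so the bound passes to the limit. Finally let the box grow.

(iii) In each finite system, record the best join containing $e$ and the best join avoiding $e$, as in the excitation metastate of [NS1]. The variable $\ell_e$ is independent of the collection formed by these four joins and $(\ell_f)_{f\neq e}$. This independence survives a subsequential limit. Given the collection, $(M,M')$ has at most four possible values, while $\ell_e$ has no atoms. ∎

## 3. The level sets of $\lambda$

For an edge $e=uv$ put
$$h(e)=\tfrac12\big(\lambda(u)+\lambda(v)+\ell_e\big).$$
Then $h(e)\ge\max(\lambda(u),\lambda(v))$ and
$$\ell_e=(h(e)-\lambda(u))+(h(e)-\lambda(v)).\tag{2}$$

A *cluster of level $t$* is a component of the graph with vertex set $\{\lambda<t\}$ and edge set $\{h<t\}$. Write $D_t(x)$ for the cluster of $x$; it is empty if $t\le\lambda(x)$. A *boundary pair* of a cluster $D$ is a pair $(u,e)$ with $u\in D$, $e\ni u$, and $e$ not an edge of $D$. Let $n(F,D)$ be the number of boundary pairs with $e\in F$.

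We use the following theorem [Se]; see also [Ki, §2].

**Theorem (Sebő).** Let $F$ be a minimum-cardinality $S$-join in a finite connected bipartite graph, and let $r$ be a vertex. Give weight $-1$ to the edges of $F$ and $+1$ to the others. Let $\operatorname{dist}(z)$ be the least weight of a path from $r$ to $z$. If $K$ is a component of the subgraph induced by $\{\operatorname{dist}\le i\}$, then the number of edges of $F$ leaving $K$ is $\mathbf 1\{r\notin K\}$.

Recall that $|F|+\operatorname{dist}(z)$ is the minimum size of an $(S\oplus\{r\}\oplus\{z\})$-join.

**Lemma 5.** Almost surely, every finite cluster $D$ satisfies
$$n(M,D)=n(M',D)=1,\qquad n(M_x,D)=\mathbf 1\{x\notin D\}\quad\text{for all }x.$$
For almost every $t$, every infinite cluster of level $t$ has $n(M,D)=n(M',D)=0$.

*Proof. Step 1: finite volume.* Merge the outer endpoints of $E(\Lambda)$ into one vertex $\infty$. Let $S$ be whichever of $T\cap\Lambda$ and $(T\cap\Lambda)\cup\{\infty\}$ has odd size. Set $M_\infty=M$. Then each $M_x$ is the shortest $(S\oplus\{x\})$-join, and $\lambda(x)$ is its length.

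Suppose first that the lengths are even integers. Subdivide each $e$ into $\ell_e$ unit edges, which gives a bipartite graph. Let $z$ be at distance $a$ from $u$ on $e=uv$. The shortest $(S\oplus\{z\})$-join has length
$$\min\{\lambda(u)+a,\ \lambda(v)+\ell_e-a\},$$
whose maximum along $e$ is $h(e)$. Sebő's theorem with $F=M_x$ and $r=x$ gives $n(M_x,D)=\mathbf 1\{x\notin D\}$.

Scaling and rational approximation extend this to generic lengths, at all levels other than the values of $\lambda$ and $h$.

*Step 2: the limit.* Use an almost surely convergent representation, normalized by $\lambda(0)=0$. Take $t$ outside the countable set of limiting values of $\lambda$ and $h$. The level graphs then converge locally. This proves the claims about $M$ and $M_x$ for finite clusters. It also shows that $n(M,D)\le1$ for infinite clusters. A finite cluster is unchanged when its level is slightly lowered, so no levels need be excluded for finite clusters.

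*Step 3: infinite clusters and $M$.* At each level $t$, let every boundary pair of a cluster send mass $dt$ to that cluster's boundary pair in $M$, if there is one. By (2), the expected mass sent from a vertex is finite. By mass transport, for almost every $t$, a cluster with $n(M,D)=1$ has finitely many boundary pairs.

If such a cluster were infinite, the set $\{h\ge t\}$ would be finite and nonempty. Then $h$ would attain its maximum on a finite nonempty set, contradicting stationarity.

*Step 4: the join $M'$.* For $F=M$ or $M'$, identity (2) and mass transport show that the mean length of $F$ per vertex is
$$\mathbb E\int\#\{e\in F:(0,e)\text{ is a boundary pair of }D_t(0)\}\,dt .$$
Averaging within clusters, the finite clusters contribute
$$\mathbb E\int \mathbf 1\{0<|D_t(0)|<\infty\}\,\frac{n(F,D_t(0))}{|D_t(0)|}\,dt,$$
where $|D|$ counts vertices.

By (1), $M$ and $M'$ have the same mean length. For finite $D$, both $n(M,D)$ and $n(M',D)$ have the parity of $|T\cap D|$, so $n(M',D)\ge1$. Equality of the means forces $n(M',D)=1$, and forces the contribution of infinite clusters to vanish. ∎

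Let $D$ be a finite cluster of level $t$, and let $z\in D$. Call an edge set $F\subset D$ *rooted at $z$* if $n(F,D')=\mathbf 1\{z\notin D'\}$ for all clusters $D'\subset D$. For such $F$, identity (2) gives
$$\ell(F)=\int_{-\infty}^t\ \sum_{D'\subset D\text{ of level }t'}n(F,D')\,dt'=c_D+\lambda(z),\tag{3}$$
where $c_D$ does not depend on $F$ or $z$.

By Lemma 5, $M_z\cap D$ is rooted at $z$. If $(b,e)$ is the boundary pair of $D$ in $M$, then $M\cap D$ is rooted at $b$. The same holds for $M'$.

## 4. The structure of a domain wall

Put $\gamma=M\oplus M'$. In this section we assume $\mathbb P(\gamma\ne\emptyset)>0$ and condition on this invariant event.

All degrees in $\gamma$ are even. A cycle $C\subset\gamma$ would satisfy $0\le w(C)=-w'(C)\le0$, contradicting genericity. So $\gamma$ is a forest. Counting edges in large boxes, as in Burton–Keane [BK], gives $\mathbb E\deg_\gamma(0)\le2\,\mathbb P(\deg_\gamma(0)>0)$. Hence $\gamma$ is a disjoint union of bi-infinite paths. Orient them by independent fair coins.

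Let $\pi(x)$ be the vertex of $\gamma$ nearest to $x$, with ties broken lexicographically. The cells $\pi^{-1}(v)$ are finite by mass transport. Order the cells along each path, and order each cell lexicographically. This enumerates the vertices attached to the path through $\pi(0)$ as $(x_j)_{j\in\mathbb Z}$, with $x_0=0$. The map $\Theta$ that moves the origin to $x_1$ is invertible and preserves the measure.

Let $\xi_j$ be the $w$-weight of the arc from $\pi(0)$ to $\pi(x_j)$, taken with a minus sign when $j<0$. The process $\xi$ has stationary increments.

**Lemma 6.** Almost surely, for every $R$,
$$\frac1n\#\{1\le j\le n:|\xi_j|\le R\}\longrightarrow0 .$$

*Proof.* Consider the skew product that applies $\Theta$ and adds $\xi_1$ to an extra real coordinate $a$. It preserves $\mathbb P\times\text{Lebesgue}$. For $f\in C_c(\mathbb R)$, Birkhoff's theorem shows that
$$\frac1n\sum_{j=1}^nf(a+\xi_j)\quad\text{and}\quad\frac1n\sum_{j=1}^nf(a+\xi_{-j})$$
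converge almost everywhere. By the mean ergodic theorem their limits agree. Uniform continuity extends both statements to $a=0$. Using a countable dense family of $f$, the forward and backward empirical measures of $\xi$ converge vaguely to the same sub-probability measure $\mu$.

Let $e$ be the edge of $\gamma$ leaving $\pi(0)$. The values $\xi_j$ for $j\le0$ can be computed without knowing $\ell_e$. So can the values $\xi_j-w(e)$ for large $j$. Their empirical limits are $\mu$ and the translate of $\mu$ by $-w(e)$.

If $\mu\ne0$, these two finite measures determine $w(e)$. Then $\ell_e$ is determined by $M$, $M'$, the other lengths, and the direction of $e$. There are countably many directed edges, so Lemma 4(iii) gives $\mu=0$ almost surely. ∎

Suppose a finite cluster $D$ meets $\gamma$. By Lemma 5, $\gamma\cap D$ is a single arc. Of its entry and exit edges, one lies in $M$ and the other in $M'$. Give $D$ the sign $+1$ if the entry edge is in $M$, and $-1$ otherwise.

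Let $\chi_t(x)$ be the sign of $D_t(x)$. Set $\chi_t(x)=0$ if that cluster is infinite or misses $\gamma$. If $u$ precedes $v$ on a path of $\gamma$, then
$$w(\gamma[u,v])=\int_{\mathbb R}\big(\chi_t(u)-\chi_t(v)\big)\,dt.\tag{4}$$

It suffices to check this for one edge $e=uv$. Above level $h(e)$ the two clusters coincide. Below it, they are finite for almost every $t$ by Lemma 5. When they are nonempty, $e$ is the exit edge of $D_t(u)$ and the entry edge of $D_t(v)$. Now (2) gives (4).

Write $\gamma^-(v)$ for the part of the path before $v$, and put
$$\Gamma_x=M\oplus M_x.$$

**Lemma 7.** Almost surely:

(i) all clusters are finite, and $\gamma$ is a single path;

(ii) for one of its two orientations, $\chi_t(x)=1$ for every $x$ and all sufficiently large $t$;

(iii) with that orientation, each $\Gamma_x$ is a ray from $x$ that eventually follows $\gamma$ backwards.

*Proof.* (i) Suppose some cluster is infinite. Then for each $x$, the cluster $D_t(x)$ is infinite for large $t$. So $g(x)=\int\chi_t(x)\,dt$ is finite and stationary. By (4),
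$$\xi_j=g(\pi(0))-g(\pi(x_j)).$$
The ergodic theorem now contradicts Lemma 6.

Thus the clusters $D_t(0)$ are finite, and they exhaust the lattice as $t\to\infty$. Each meets $\gamma$ in at most one arc, so $\gamma$ is a single path.

(ii) For any $x$, we have $\chi_t(x)=\chi_t(0)\neq0$ for large $t$. Suppose that, with positive probability, both signs occur at arbitrarily high levels. On this event let $\hat D(x)=D_{\lambda(x)+r}(x)$, where $r$ is the least integer such that $\chi_t(x)$ takes both signs below level $\lambda(x)+r$.

*Claim.* Let $o\in\gamma$ lie at or beyond either end of the arc $\gamma\cap\hat D(x)$. There are $(\{x\}\oplus\{o\})$-joins $P,P'$ with $w(P)+w'(P')<0$. They use only edges of $\hat D(x)$ and of the arc from that end to $o$.

Everything used below is symmetric under reversing $\gamma$ and under exchanging $M$ with $M'$. So we may assume that $o$ lies in the forward direction, and that there are clusters $D_i=D_{t_i}(x)\subset\hat D(x)$, with $t_1<t_2$, whose signs are $-1$ and $+1$ respectively.

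Let $b_i$ be the last vertex of $\gamma$ in $D_i$. The exit edge of $D_1$ is in $M$, and that of $D_2$ is in $M'$. Set
$$P=(\Gamma_x\cap D_1)\cup\gamma[b_1,o],\qquad P'=((M'\oplus M_x)\cap D_2)\cup\gamma[b_2,o].$$
These are joins of the required kind. By (3), and since $w'=-w$ on $\gamma$,
$$w(P)+w'(P')=2\lambda(x)-\lambda(b_1)-\lambda(b_2)+w(\gamma[b_1,b_2]).$$

Every subcluster of $D_i$ containing $b_i$ has the same exit edge as $D_i$, and hence the same sign. Therefore (4) gives
$$w(\gamma[b_1,b_2])\le-(t_1-\lambda(b_1))+(t_2-t_1)-(t_2-\lambda(b_2)).$$
So $w(P)+w'(P')\le2(\lambda(x)-t_1)<0$, which proves the claim.

If $\hat D(x)$ and $\hat D(y)$ are disjoint, apply the claim to both, taking $o$ to be the last vertex of the earlier arc. The joins for $x$ are edge-disjoint from those for $y$, so $\{x,y\}$ is negative.

Now take $k$ deterministic points whose mutual distances tend to infinity. By stationarity, the probability that two of their sets $\hat D$ meet tends to zero. By Lemma 4(ii), our event has unconditioned probability at most $1/k$. Since $k$ is arbitrary, this is a contradiction.

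(iii) Let $v$ be the first vertex of $\gamma$ in a cluster of sufficiently high level. Then every cluster containing $v$ has sign $+1$. Consequently $F=M\oplus\gamma^-(v)$ satisfies $n(F,D)=\mathbf 1\{v\notin D\}$ for all $D$. By (3) and genericity, $F\cap D=M_v\cap D$ whenever $v\in D$. Hence $\Gamma_v=\gamma^-(v)$.

Given $x$, take clusters $D\subset D'$ containing $x$ and $v$. By (3), $M_x$ and $M_v$ have equal length on the edges of $D'$ outside $D$. By genericity they agree there. So $\Gamma_x\oplus\gamma^-(v)$ is finite.

Finally, $\Gamma_x$ has no cycle, by minimality and genericity, and its only odd vertex is $x$. It is therefore a ray from $x$. ∎

## 5. Flipping half of the wall

Let $\kappa$ be the average of the conditional laws of $M$ and $M'$ given $(\ell,T)$. To prove Proposition 3, it suffices to show that $\kappa$ is almost surely a point mass. **Suppose that it is not.** By ergodicity of $(\ell,T)$, it is then almost surely not a point mass.

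Given $\omega$, sample $M',M''$ independently from $\kappa$. Since $\kappa$ is a mixture of two bulk limits, Lemmas 5–7 apply to both samples.

If both differ from $M$, their walls share a past ray, namely a tail of $\Gamma_0$. If these walls were distinct, their first point of divergence would be a single equivariantly chosen vertex. That is impossible, so $M'=M''$.

Thus the restriction of $\kappa$ to the complement of $\{M\}$ is a single atom of positive mass. Write this atom as $M\oplus\gamma(\omega)$. Then **$\gamma$ is an equivariant function of $\omega$, defined almost surely**, and the conclusions of Lemmas 5–7 hold for it. Orient it as in Lemma 7, and define $\Theta$ and $\xi$ as before, now under the law of $\omega$.

A superscript $z$ denotes evaluation at $\tau_z\omega$. The definitions give
$$\Gamma_y^y=\Gamma_y,\qquad \Gamma_y\oplus\Gamma_y^0=\Gamma_0\oplus\Gamma_0^y.\tag{5}$$

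**Lemma 8.** Almost surely, $\gamma\oplus\gamma^0$ is finite.

*Proof.* Let $m(x)$ be the first vertex of the ray $\Gamma_x$ from which the rest of the ray is $\gamma^-(m(x))$. Let $q(x)$ be the number of steps from $x$ to $m(x)$. All the variables $q(x)$ and $q^z(x)$ have the same law. Let $A_y$ be the event that $m(0)$ strictly precedes $m(y)$ on $\gamma$.

Fix $\varepsilon>0$. Choose $K_0$ with $\mathbb P(q(0)>K_0)\le\varepsilon/3$. Choose $K\ge K_0$ so that, with probability at least $1-\varepsilon/3$, every arc of $\gamma$ with endpoints in $B_{K_0}$ lies in $B_K$.

As $y\to\infty$, the following hold outside an event of probability $\varepsilon+o(1)$:

- $q(0)\le K_0$ and $q^y(0)\le K_0$;
- $\gamma^y$ has the arc property just stated;
- $q^y(y)\le|y|_\infty-K_0$.

Assume these and $A_y$. Then $v=m(0)$ lies on $\Gamma_y$, and the rest of that ray after $v$ is $\gamma^-(v)$. Also $v$ is at least $q^y(y)$ steps along $\Gamma_y=\Gamma_y^y$. Hence $v\in\gamma^y$ and $(\gamma^y)^-(v)=\gamma^-(v)$.

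So $\Gamma_0$ and $\Gamma_0^y$ differ only on their initial segments and on the arc of $\gamma^y$ between $v$ and $m^y(0)$. By (5),
$$\Gamma_y\oplus\Gamma_y^0\subset B_K.\tag{6}$$

Fix an integer $R>K$. With probability tending to one, the initial segment of $\Gamma_y$ avoids both $B_R$ and the finite arc spanned by $\gamma\cap B_R$. Then $\Gamma_y\cap B_R$ is either $\gamma\cap B_R$ or empty. The same holds with superscript $0$.

Under our assumptions neither intersection is empty. Indeed, $\Gamma_y$ runs from $B_K$ to infinity, so it has an edge in $B_R$ outside $B_K$. By (6), this edge also belongs to $\Gamma_y^0$.

Let $W_R$ be the event that $\gamma\oplus\gamma^0$ has an edge in $B_R$ outside $B_K$. We have shown that
$$\limsup_{y\to\infty}\mathbb P(A_y\cap W_R)\le\varepsilon .$$

Let $\mathcal Y=\{jLe_1:0<|j|\le k\}$. For $x=0,Le_1,\dots,kLe_1$, consider the event that $m(x)$ strictly follows $m(x+y)$ for all $y\in \mathcal Y$. These $k+1$ events are disjoint and equally likely. Ties have vanishing probability as $L\to\infty$. Hence the probability that no $A_y$ with $y\in \mathcal Y$ occurs is at most $1/(k+1)+o(1)$.

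It follows that $\mathbb P(W_R)\le2k\varepsilon+1/(k+1)$. Letting $R\to\infty$ gives the same bound for the probability that $\gamma\oplus\gamma^0$ is infinite. Now let $\varepsilon\to0$ and then $k\to\infty$. ∎

The paths $\gamma$ and $\gamma^0$ have the same far past, a tail of $\Gamma_0=\Gamma_0^0$. By Lemma 8 they also have the same far future. Since $M^0=M\oplus\Gamma_0$, we have $w^0=-w$ in the far past and $w^0=w$ in the far future. Since cells are finite, $\pi^0=\pi$ outside a finite set.

Consequently there are finite random $a_\pm\in\mathbb Z$ and $c_\pm\in\mathbb R$ such that
$$\xi^0_j=\pm\,\xi_{j+a_\pm}+c_\pm\qquad\text{for all sufficiently large }\pm j .$$
By stationarity of increments, the family $(\xi_j^0-\operatorname{sgn}(j)\xi_j)_{j\in\mathbb Z}$ is tight.

Thus the measure-preserving map $\Theta^{-i}\tau_0\Theta^i$ negates increments to the left of $i$ and preserves those to the right, up to uniformly tight errors. Composing at most $m$ such maps gives the following property.

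**(F)** For every $m$ and $\varepsilon>0$ there is $K$ such that the following holds. For all integers $j_0\le\dots\le j_m$ and signs $\sigma_1,\dots,\sigma_m$, the vector $\Delta=(\xi_{j_r}-\xi_{j_{r-1}})_{r=1}^m$ can be coupled with a copy $\Delta'$ of itself so that
$$\mathbb P\big(\max_r|\Delta_r'-\sigma_r\Delta_r|>K\big)\le\varepsilon .$$

## 6. Two incompatible growth bounds

**Lemma 9.** We have $\mathbb E|\xi_1|<\infty$ and
$$\mathbb E\log(1+|\xi_n|)\le(\tfrac13+o(1))\log n.$$

*Proof.* The increment $\xi_1$ vanishes unless $0$ is last in its cell. In that case $|\xi_1|$ is the length of an edge at $\pi(0)$. Mass transport gives $\mathbb E|\xi_1|\le2d\,\mathbb E\ell_e$.

Put $\zeta_j=\lambda(\pi(x_j))-\lambda(\pi(0))$. For $v\in\gamma$, let $b(v)$ be the Lebesgue measure of $\{t:\chi_t(v)=-1\}$, which is finite by Lemma 7. By (4),
$$\xi_j-\zeta_j=2b(\pi(x_j))-2b(\pi(0)).$$
This is a tight family.

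Let $L=\lceil n^{0.55}\rceil$ and $D=D_{\lambda(0)+L^{0.6}}(0)$. Fix a shortest lattice path from $0$ to $x\in B_L$. By Lemma 4(i), at each dyadic scale the squared increments of $\lambda$ over the dyadic subpaths have total expectation $O(L)$. Summing over scales, the maximum of $|\lambda-\lambda(0)|$ along the path has $L^2$ norm $O(\sqrt L\log L)$.

The largest edge length on this path has $L^2$ norm $O(\sqrt L)$. The $\ell$-distance from $x$ to $\pi(x)$ is tight. Therefore
$$\max_{x\in B_L}\mathbb P(\pi(x)\notin D)\to0.\tag{7}$$

The probability that fewer than $\eta L^d$ points of $B_L$ follow $0$ in the enumeration is at most $\eta+L^{-d}$. Indeed, in a cube of side $L$, only the last $\lceil\eta L^d\rceil$ points can have the corresponding property.

Combine this with (7), Markov's inequality and $n=o(L^d)$. With probability tending to one, $D$ contains $\pi(0)$ and some $\pi(x_j)$ with $j\ge n$. Since $\gamma\cap D$ is an arc, $D$ then contains $\pi(x_n)$. Hence $\mathbb P(\zeta_n>2L^{0.6})\to0$.

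The same argument applies to $\zeta_{-n}$, which has the law of $-\zeta_n$. As $L^{0.6}=o(n^{1/3})$, we obtain $\mathbb P(|\xi_n|>n^{1/3})\to0$. Finally,
$$\mathbb E\log(1+|\xi_n|)\le\log(1+n^{1/3})+\mathbb P(|\xi_n|>n^{1/3})\log n+\mathbb E|\xi_n|/n,$$
and the last term is bounded. ∎

**Lemma 10.** Let $\xi$ be any process with stationary increments, $\xi_0=0$ and $\mathbb E|\xi_1|<\infty$. If it satisfies (F) and the conclusion of Lemma 6, then
$$\limsup_{n\to\infty}\frac{\mathbb E\log(1+|\xi_n|)}{\log n}\ge\frac12 .$$

*Proof. Step 1: anticoncentration.* Fix integers $m,N\geq1$ and a real $R\ge1$. In the notation of (F), let $\mathcal A_u$ be the event that, for some $y\ge u$,
$$\#\{r:|\Delta_r|\ge y\}\ge N\quad\text{and}\quad\Big|\sum_r\Delta_r\Big|\le Ry .$$
We claim that
$$\limsup_{u\to\infty}\ \sup_{j_0\le\dots\le j_m}\mathbb P(\mathcal A_u)\le6R/\sqrt N.\tag{8}$$

Apply (F) with independent uniform signs, and take $u\ge2mK$. Suppose the coupling succeeds and $\Delta'$ satisfies $\mathcal A_u$. Then the $N$-th largest value $y_*$ of $|\Delta_r|$ is positive, and $|\sum\sigma_r\Delta_r|\le4Ry_*$.

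Given $\Delta$, Erdős's Littlewood–Offord inequality [Er] shows that $\sum\sigma_r\Delta_r$ falls in any half-open interval of length $2y_*$ with probability at most $N^{-1/2}$. At most $6R$ such intervals cover $[-4Ry_*,4Ry_*]$. This proves (8).

*Step 2: a monotone quantity.* Let $U$ be uniform on $(0,1)$, and let $i,j$ be uniform integers in $[0,n)$. Take these independent of each other and of $\xi$. Define
$$a(n)=\mathbb E\log\big(1+|\xi_i-\xi_j|/U\big).$$

Split $[0,kn)$ into $k$ blocks of length $n$, and condition on $\xi$. Let $F_b$ be the distribution function of $|\xi_i-\xi_j|/U$ when $i,j$ are sampled from block $b$. Put $F=k^{-1}\sum_bF_b$. Let $G$ be the corresponding distribution function when $i,j$ are sampled from all of $[0,kn)$.

At $x>0$, these functions are averages of the positive definite kernel $(1-|\xi_i-\xi_j|/x)_+$. Convexity of the associated quadratic form gives $G\le F$. In terms of quantile functions,
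$$a(kn)-a(n)=\int_0^1\mathbb E\log\frac{1+G^{-1}(p)}{1+F^{-1}(p)}\,dp,\tag{9}$$
and the logarithm is always nonnegative.

*Step 3: growth of each quantile.* Fix $p\in(0,1)$ and $0<\alpha<1/2$. Put $x=F^{-1}(p)$. For fixed $k$, Lemma 6 implies that $x\to\infty$ in probability as $n\to\infty$. When $x>0$, continuity gives $F(x)=p$.

Choose $\delta\in(0,1)$ with
$$p':=\Big(\frac p{1-\delta}\Big)^2+4\delta<p.$$
Call block $b$ *active* if $F_b(x)\le1-\delta$. The fraction of inactive blocks is at most $p/(1-\delta)$.

Independently sample two indices $i_b,j_b$ from each block, and two indices $i,j$ from $[0,kn)$. In an active block, $|\xi_{i_b}-\xi_{j_b}|\ge\delta x/2$ with conditional probability at least $\delta/2$.

If $|\xi_i-\xi_j|\le k^\alpha x$, then one of the following occurs.

1. *Fewer than $\delta k$ active blocks lie strictly between $i$ and $j$.* Both indices lie in inactive blocks with conditional probability at most $(p/(1-\delta))^2$. Given one index, at most $2\delta k+3$ active blocks can contain the other. So this case has conditional probability at most $p'+6/k$.

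2. *At least $\delta k$ active blocks lie between them, but fewer than $\delta^2k/4$ of their sampled increments have size at least $\delta x/2$.* By Chebyshev's inequality, this has conditional probability at most $8/(\delta^2k)$.

3. *At least $\delta^2k/4$ of those increments have size at least $\delta x/2$, and $|\xi_i-\xi_j|\le k^\alpha x$.* List $i$, $j$ and the sampled indices of the intervening blocks in increasing order. They are independent of $\xi$. Apply (8) with $N=\lceil\delta^2k/4\rceil$ and $R=2k^\alpha/\delta$. The upper limit as $n\to\infty$ of the unconditional probability of this case is at most $24\delta^{-2}k^{\alpha-1/2}$.

The value $G(k^\alpha x)$ is at most the conditional probability that $|\xi_i-\xi_j|\le k^\alpha x$. Markov's inequality therefore gives
$$\lim_{k\to\infty}\limsup_{n\to\infty}\mathbb P\big(G(k^\alpha x)\ge p\big)=0.$$

If $G(k^\alpha x)<p$ and $x\ge1$, the logarithm in (9) is at least $\alpha\log k-\log2$. By Fatou's lemma,
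$$\liminf_{k\to\infty}\liminf_{n\to\infty}\frac{a(kn)-a(n)}{\log k}\ge\alpha.$$
Fixing a large $k$ and summing along its powers gives $\limsup_n a(n)/\log n\ge\alpha$. Since $a(n)\le1+\max_{0\le j<n}\mathbb E\log(1+|\xi_j|)$, the lemma follows. ∎

Lemmas 9 and 10 contradict each other. So $\kappa$ is a point mass, and **Proposition 3 is proved**.

## 7. From bulk limits to all ground states

Let $s^*$ be the configuration corresponding to $M^*$. Define
$$\eta_k=\sup_\Phi\frac1{|E(\Lambda_k)|}\sum_{e\in E(\Lambda_k)}\mathbb P\big(s_e^{\Lambda_k,\Phi}\ne s^*_e\big).$$
Then $\eta_k\to0$. Indeed, any sequence of growing finite systems has a bulk limit along a subsequence, and Proposition 3 identifies that limit. As noted in the proof of Lemma 4, we may test the convergence against the measurable function $\mathbf 1\{e\in M^*(\ell,T)\}$. So the probability of disagreement at each edge through the origin tends to zero.

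A near-ground state can be selected using all the couplings, so this estimate does not apply to it directly. We compare it with the ground state of a sparsely perturbed system.

### Proof of Theorem 1(b)

Define
$$\varphi(x,c)=\int |x-u|\,\mathbf 1\{u\text{ is strictly between }c\text{ and }x,\ |x-u|\le1\}\,\nu(du),$$
and put $\psi(a)=\sup_c\nu\{x:\varphi(x,c)\le a\}$.

We first check that $\psi(a)\to0$ as $a\downarrow0$. If $0<r\le1$ and $|x-c|>r$, then $\varphi(x,c)$ is at least
$$\varphi_r(x)=\min\Big\{\int_{(x-r,x)}|x-u|\,\nu(du),\ \int_{(x,x+r)}|x-u|\,\nu(du)\Big\}.$$
Since $\nu$ is atomless, $\varphi_r>0$ holds $\nu$-almost everywhere, and $\sup_c\nu[c-r,c+r]\to0$ as $r\downarrow0$. These two facts give the assertion.

Choose measurably a configuration $s=s(J)$ attaining $Y_{n,\delta}$. Call the cubes $\Lambda_k+(k+1)z$ contained in $\Lambda_n$ *blocks*. Their edge sets are disjoint. Let $N$ be their number, and put $m=|E(\Lambda_k)|$.

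On each block $Q$, let $\bar s$ be the free ground state of $Q$. For $e\in E(Q)$ we have $\bar s_e=\operatorname{sgn}(J_e-c_e)$, where the threshold $c_e$ depends only on the other couplings of $Q$.

Independently in each block, choose a uniform edge $e=e_Q$ and a fresh sample $u$ from $\nu$. Replace $J_e$ by $u$ if $u$ lies strictly between $c_e$ and $J_e$ and $|u-J_e|\le1$. Call the new couplings $J'$. Then
$$J'_{e_Q}=J_{e_Q}-t_Q\bar s_{e_Q},\qquad 0\le t_Q\le1,$$
and the free ground state of $Q$ is unchanged.

Let $s'$ be the free ground state of $\Lambda_n$ for $J'$. Given $J'$ outside $E(Q)$, the restriction of $s'$ to $E(Q)$ minimizes a finite system $(Q,\Phi)$.

The pair $(e_Q,J'|_{E(Q)})$ is independent of those outside couplings. Its law is at most twice the product of the uniform law and $\nu^{E(Q)}$, because $J'|_{E(Q)}$ equals either the original vector or the vector with $e_Q$ resampled. Under the product law, the minimizers of $(Q,\Phi)$ and $(Q,0)$ disagree at $e_Q$ with probability at most $2\eta_k$. Hence
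$$\mathbb P(s'_{e_Q}\ne\bar s_{e_Q})\le4\eta_k.\tag{10}$$

Optimality of $s'$ for $J'$ and near-optimality of $s$ for $J$ give
$$2\sum_Qt_Q\big(\mathbf 1\{s_{e_Q}\ne\bar s_{e_Q}\}-\mathbf 1\{s'_{e_Q}\ne\bar s_{e_Q}\}\big)\le\delta n^d.$$
The configuration $s$ does not depend on the auxiliary randomness. Taking expectations and using (10),
$$\frac1m\,\mathbb E\sum_Q\sum_{e\in E(Q)}\varphi(J_e,c_e)\mathbf 1\{s_e\ne\bar s_e\}\le\frac{\delta n^d}2+4\eta_kN.$$

Separate the edges with $\varphi(J_e,c_e)\le a$. Then add the disagreements between $\bar s$ and $s^*$, and the edges outside the blocks. This yields
$$\limsup_{n\to\infty}\frac{\mathbb EY_{n,\delta}}{n^d}\le C_d\Big(\psi(a)+\frac{\eta_k}a+\eta_k+\frac1k\Big)+\frac{m\delta}{2a}.$$
Let $\delta\to0$, then $k\to\infty$, then $a\to0$. ∎

### Proof of Theorem 1(a) and (c)

Tile $\mathbb Z^d$ by cubes $Q$ of side $k$. By (1), the restriction of any ground state to $Q$ has excess energy at most $2Z_Q$. Also $\mathbb EZ_Q=O(k^{d-1})$.

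Let $Y_Q$ be the largest number of disagreements with $s^*$ among configurations on $Q$ with excess energy at most $2Z_Q$. By (b) and Markov's inequality, $\mathbb EY_Q=o(k^d)$. The ergodic theorem gives, almost surely,
$$\limsup_{R\to\infty}\ \sup_{s\text{ ground state}}\frac{\#\{e\in E(B_R):s_e\ne s^*_e\}}{|B_R|}\le\frac{\mathbb EY_Q}{k^d}.$$
Letting $k\to\infty$ proves (a).

Under a stationary joint law, the disagreement set is stationary and has density zero. It is therefore empty, which proves (c). ∎

### Proof of Corollary 2

(i) Every subsequential limit of the periodic joint laws is stationary and supported on ground states. By Theorem 1(c), it is the law of $(J,s^*(J))$. Since the marginal of $J$ is fixed, the convergence holds in probability.

Antiperiodic conditions amount to flipping the couplings on a distant seam. This leaves the joint law near the origin unchanged.

(ii) Write $\mathcal E_n=\min H_{\Lambda_n}$, and let $\mathcal E_Q$ be the free ground state energies of the blocks in the proof of (b). The derivative of a ground state energy in $J_e$ is $-s_e$. The Gaussian Poincaré inequality gives
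$$n^{-d}\operatorname{Var}\Big(\mathcal E_n-\sum_Q\mathcal E_Q\Big)\le C_d\Big(\eta_n+\eta_k+\frac1k+\frac kn\Big).$$
The $\mathcal E_Q$ are i.i.d. with finite variance. Letting $n\to\infty$ and then $k\to\infty$ shows that $n^{-d}\operatorname{Var}\mathcal E_n$ converges and that the limit law is Gaussian. Krishnan and Ray [KR] likewise pass from uniqueness to a central limit theorem, for the monomer-dimer model.

For nondegeneracy, Gaussian integration by parts and homogeneity give $\operatorname{Cov}(\mathcal E_n,\sum_{e\in E(\Lambda_n)}J_e^2)=\mathbb E\mathcal E_n$. Optimizing over edge-disjoint unit squares shows that $\mathbb E\mathcal E_n\le-cn^d$ for large $n$, with $c>0$. By Cauchy–Schwarz,
$$\operatorname{Var}\mathcal E_n\ge\frac{(\mathbb E\mathcal E_n)^2}{2|E(\Lambda_n)|}\ge c'n^d$$
for some $c'>0$. ∎
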